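\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\D}{\partial}
\newcommand{\la}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\erfc}{erfc}

\begin{document}

\title{Boundary layers interactions along edges and vertices:\\ the inviscid limit in a box}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the inviscid limit for the three-dimensional Navier-Stokes equations with the no-slip condition in a cube and in a square duct. In these domains, boundary layers of amplitude one meet transversally, so that the viscous flow has no uniform regularity in the directions tangent to the walls. For every initial velocity which extends analytically by reflection, the Navier-Stokes solution remains strong on a time interval independent of the viscosity $\nu$, and converges in $L^2$ to the Euler solution at the optimal rate $(\nu t)^{1/4}$. The initial velocity is independent of $\nu$ and need not vanish on the walls. We also derive the nonlinear system which governs the interaction of two layers along an edge. The proof rests on weighted estimates for the Stokes system which are uniform in $\nu$ up to the edges and vertices.
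\end{abstract}

\section{Introduction}

The motion of an incompressible fluid of viscosity $\nu>0$ in a container $\Omega$ is described by the Navier-Stokes equations
\begin{equation}\label{NS}
\dt u^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \Div u^\nu=0,\qquad u^\nu|_{t=0}=u_0,
\end{equation}
together with the no-slip condition
\begin{equation}\label{BC}
u^\nu|_{\D\Omega}=0 .
\end{equation}
As $\nu\to0$, one expects $u^\nu$ to approach the solution $u^0$ of the Euler equations, which is merely tangent to $\D\Omega$. In Prandtl's theory the two flows differ by a layer of amplitude one and thickness $\sqrt\nu$. Kato \cite{Ka} showed that convergence in the energy norm is equivalent to the vanishing of the dissipation. Whether this takes place for general smooth flows is open; see the survey \cite{MM}.

\bigskip\noindent
Outside symmetric or specially stable flows, the known positive results require analyticity along the wall. Sammartino and Caflisch \cite{SC} treated analytic data in a half-space, and other proofs were given in \cite{WWZ,NN}. Analyticity is only needed near the wall, by the works of Maekawa \cite{Ma}, Fei, Tao and Zhang \cite{FTZ}, and Kukavica, Vicol and Wang \cite{KVW}. Plane domains with an analytic boundary are considered in \cite{BNNT}, and rough patches or point vortices at a positive distance from a flat wall in \cite{HWYZ,WYZ}. With Sobolev regularity along the wall, the layer can be violently unstable \cite{Gr,GD}.

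\bigskip\noindent
These theories do not apply when two layers meet transversally. Each layer then varies on the scale $\sqrt\nu$ in a direction tangent to the other one. Nguyen and Sueur \cite{NSu} pointed out this obstruction and began the study of such interactions, in the case of a wall crossed by a vortex sheet. They worked with plane parallel flows, for which the pressure vanishes and \eqref{NS} reduces to two scalar linear equations solved in turn. They left the nonlinear problem open.

The most common instance of the same obstruction is a container with flat walls, where the layers of two walls meet along each edge. This is the corner layer of Carrier \cite{Ca} and Rubin \cite{Ru}. To our knowledge, the inviscid limit for general analytic data has not been established in such a domain, even in a square. We establish it here for the full three-dimensional equations.

\bigskip\noindent
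Precisely, let $\TT=\RR/2\pi\mathbb Z$ and
$$\Omega=(0,\pi)^2\times I,\qquad I=(0,\pi)\ \text{(the cube)}\quad\text{or}\quad I=\TT\ \text{(the duct)}.$$
We put $b_j=\sin x_j$, except that $b_3=1$ in the duct. We call $u_0$ \emph{admissible} if it is the restriction of a real-analytic divergence-free field on $\TT^3$ which is invariant under the reflections in the walls. This means that, for each walled direction $j$, the component $u_{0,j}$ is odd in $x_j$ and the other two are even in $x_j$. Such fields are dense among the divergence-free fields in $L^2(\Omega)$ which are tangent to the boundary. An example is the Taylor-Green vortex
$$u_0=(\sin x_1\cos x_2\cos x_3,\ -\cos x_1\sin x_2\cos x_3,\ 0).$$
On some interval $[0,T_0]$, the Euler solution $(u^0,p^0)$ issued from an admissible datum keeps these symmetries and is analytic on $\TT^3$, with uniform bounds \cite{BB,KV}.

\bigskip\noindent
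Let us describe formally what happens along the edge $x_1=x_2=0$. We write $x'=(x_1,x_2)$, $u'=(u_1,u_2)$, and set
\begin{equation}\label{scaled}
(V^\nu,v^\nu)(t,X,x_3)=\big(\nu^{-1/2}(u^\nu)',\,u^\nu_3\big)(t,\sqrt\nu X,x_3),\qquad X\in\KK:=(0,\infty)^2 .
\end{equation}
The leading terms of \eqref{NS}--\eqref{BC} then give
\begin{equation}\label{edge}
\begin{aligned}
(\dt+V\cdot\nabla_X+v\D_3-\Delta_X)\,v&=-\D_3p^0(t,0,0,x_3),\\
(\dt+V\cdot\nabla_X+v\D_3-\Delta_X)\,V&=-\nabla_X\mathcal P,\\
\Div_XV+\D_3v=0,\qquad (V,v)|_{\D\KK}&=0 .
\end{aligned}
\end{equation}
This system plays the role of the linear equation for the interaction profile in \cite{NSu}. It loses a derivative in $x_3$, like the Prandtl system, and it has in addition an unknown pressure.

\bigskip\noindent
We can now state the main theorem.

\begin{theorem}\label{main}
Let $\Omega$ be the cube or the duct, and let $u_0$ be admissible. There exist $T,C>0$ with the following properties. For every $\nu\in(0,1/4]$, the Leray-Hopf solution of \eqref{NS}--\eqref{BC} is unique on $[0,T]$, is a strong solution on $(0,T]$, and satisfies
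\begin{equation}\label{rate}
\|u^\nu(t)-u^0(t)\|_{L^2(\Omega)}^2+\nu\int_0^t\|\nabla u^\nu\|^2_{L^2(\Omega)}\,ds\le C\sqrt{\nu t},\qquad 0\le t\le T .
\end{equation}
At distance at least $3\sqrt\nu$ from the vertices, hence everywhere in the duct,
\begin{equation}\label{sup}
|u^\nu_j(t,x)|\le C\,t^{-1/8}\,b_j(x),\qquad j=1,2,3 .
\end{equation}
If $u_0$ does not vanish identically on $\D\Omega$, then $\|u^\nu(t)-u^0(t)\|_{L^2}\ge C^{-1}(\nu t)^{1/4}$ on $[0,T]$.
\end{theorem}

Data in the duct which do not depend on $x_3$ give the two-dimensional inviscid limit in a square. The estimates behind Theorem \ref{main} also identify the interaction of the layers.

\begin{theorem}\label{profile}
Every sequence $\nu\to0$ has a subsequence along which the functions \eqref{scaled} converge in $L^2_{loc}((0,T]\times\overline\KK\times I)$ to a solution $(V,v)$ of \eqref{edge}. For every compact $I'\subset I$, every $k\ge1$ and almost every $t$,
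\begin{equation}\label{match}
\|v-u^0_3(t,0,0,\cdot)\|+\frac1k\sum_{i=1,2}\|V_i-X_i\,\D_iu^0_i(t,0,0,\cdot)\|\le C_{I'}\,t^{1/4}k^{1/2},
\end{equation}
where the norms are those of $L^2(\{X\in\KK:|X|<k\}\times I')$.
\end{theorem}

Since a nonzero constant has norm of order $k$, the bound \eqref{match} expresses both the initial condition and the matching with the Euler flow as $|X|\to\infty$. Finally, one can superpose a discontinuity as in \cite{NSu}, now on a general cross flow.

\begin{corollary}\label{sheet}
In the duct, let $(u_0'(x'),0)$ be admissible and let $v_0\in L^2((0,\pi)^2)$. For instance, $v_0$ may jump across curves which meet the walls or the corners. The $x_3$-independent solution of \eqref{NS}--\eqref{BC} with datum $(u_0',v_0)$ converges in $C([0,T];L^2)$ to the Euler solution $((u^0)',v^0)$, where $v^0$ is $v_0$ transported by $(u^0)'$.
\end{corollary}

\noindent
We close this Introduction with some comments.

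The mechanism is visible in \eqref{sup}. Although the layer of one wall is not regular across an edge, the fluid hardly moves in that direction. The transport operator is $\sum_j(u_j/b_j)\,b_j\D_j$, so analyticity with respect to the degenerate fields $b_j\D_j$ should be enough. The difficulty is to propagate the bound on $u_j/b_j$ against the pressure. The layers on the faces have size $\nu^{1/4}$ in $L^2$. The cross flow in the edge zone must have size $\nu$, and the flow in the vertex zone size $\nu^{5/4}$. We have to show that the pressure does not carry the large errors made on the faces into these zones. This is done in Section \ref{secStokes}, which is the main new part of the proof. We never solve the Prandtl system or \eqref{edge} beforehand.

Analytic norms built on conormal derivatives appear, for a flat wall, in \cite{WWZ,NN}. The absorption of a derivative by a shrinking radius is classical; we use it in the manner of \cite{Ch}. The gain from symmetry in Lemma \ref{proj} is of the kind exploited in \cite{EJ}.

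The result has the usual limits of the analytic theory: the time $T$ is short, and we say nothing about Sobolev data. We do not prove uniqueness for \eqref{edge}. In Corollary \ref{sheet} the jump is carried by a passive component, and the case of a fully three-dimensional vortex sheet crossing a wall remains open.

\section{Stretched coordinates}

From now on $\e=\sqrt\nu\le1/2$ and $T\le\min(1,T_0)$. Constants implied by $\lesssim$ and $\approx$ never depend on $\nu$, on $T$, or on the parameters $R,L,\mu,\alpha$ introduced below.

\subsection{The change of variables}

The fields $Z_j=b_j\D_j$ commute. Their joint flow $\Psi_\theta$, $\theta\in\RR^3$, multiplies $\tan(x_j/2)$ by $e^{\theta_j}$, and is a translation in a periodic direction. Its Jacobian matrix is diagonal, with entries
$$J_j=(\cosh\theta_j-\sinh\theta_j\cos x_j)^{-1}\qquad(J_3=1\text{ in the duct}).$$
With $J=J_1J_2J_3$, we let it act on vector fields by
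$$(\cT_\theta v)_i=(J/J_i)\,v_i\circ\Psi_\theta .$$
This group preserves the no-slip condition, and $\Div\cT_\theta v=J\,(\Div v)\circ\Psi_\theta$. Its generators are $(\cZ_jv)_i=Z_jv_i+(1-\delta_{ij})b_j'v_i$. For a vector field $v$ and a pressure $q$, we denote by
$$v_\alpha=\cZ^\alpha v/\alpha!,\qquad q_\alpha=Z^\alpha q/\alpha!,\qquad\alpha\in\mathbb N^3,$$
the Taylor coefficients in $\theta$ of $\cT_\theta v$ and $q\circ\Psi_\theta$. Note that
\begin{equation}\label{shift}
Z_jv_{\alpha,i}=(\alpha_j+1)\,v_{\alpha+e_j,i}-(1-\delta_{ij})b_j'\,v_{\alpha,i}.
\end{equation}

If $\dt v-\nu\Delta v+\nabla q=f$, the chain rule shows that $\tilde v=\cT_\theta v$ and $\tilde q=q\circ\Psi_\theta$ satisfy
\begin{equation}\label{conj}
\dt\tilde v_i-\nu\Delta\tilde v_i+\D_i\tilde q=(\cT_\theta f)_i+A_i\,\D_i\tilde q+\nu\sum_{|\beta|\le2}B_{i\beta}\,\D^\beta\tilde v_i .
\end{equation}
In the same way,
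\begin{equation}\label{conjNL}
\big(\cT_\theta(u\cdot\nabla v)\big)_i=J^{-1}\sum_j(\cT_\theta u)_j\,(\D_j+c_{ij})(\cT_\theta v)_i .
\end{equation}
The functions $A_i,B_{i\beta},c_{ij}$ of $(\theta,x)$ are analytic near $\{0\}\times\TT^3$, and $A_i,B_{i\beta}$ vanish at $\theta=0$. It will be important that \eqref{conj} does not mix the components.

\subsection{The norms}

Put
$$\rho_j=\sum_{i\ne j}b_i,\qquad |b|=b_1+b_2+b_3,\qquad r=\e+|b| .$$
In the cube, $\rho_j$ is comparable to the distance to the edges parallel to $e_j$, and $|b|$ to the distance to the vertices. We cover $\Omega$ by
$$G_0=\{\max_ib_i<\e\},\qquad G_j=\{b_j\ge\e,\ 2b_j\ge\max_ib_i\},\quad j=1,2,3 .$$
On $G_j$ we have $r\approx b_j$, and we regard $e_j$ as the direction of the nearby edge. In the duct, $r\approx1$, $G_0$ is empty and $G_3=\Omega$.

For $\e\le R\le L\le1$ let $Q^j_{R,L}=\{x\in\Omega: b_j\le L,\ b_i\le R\text{ for }i\ne j\}$. A layer of amplitude one and thickness $\e$ has norm $O((\e RL)^{1/2})$ in $L^2(Q^j_{R,L})$. This leads us to define, for $\mu\ge0$,
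$$M_\mu(g)=\sup_{j,R,L}\ (\e RL)^{-1/2}\,\|e^{-\mu\sqrt t}g\|_{L^2((0,T)\times Q^j_{R,L})}.$$
For vector fields we use
$$|f|_{0,\mu}=M_\mu(f/r),\qquad
|f|_{1,\mu}=\sum_j\sum_{i\ne j}M_\mu\Big(\frac{\mathbf 1_{G_j}}{\rho_j}\Big(|f_i|+\sum_{k\ne j}|Z_kf_i|\Big)\Big).$$
The first norm measures smallness near the vertices. The second one measures the additional smallness of the cross flow near the edges. Let $\cE$ be the space of pairs $(v,q)$, with $q$ defined up to a function of time, such that
$$v\in H^1(0,T;L^2)\cap L^2(0,T;H^2\cap H^1_0),\quad\Div v=0,\quad v|_{t=0}=0,\quad\nabla q\in L^2(0,T;L^2).$$
For $n=0,1$ we put
$$[v,q]_{n,\mu}=|\dt v|_{n,\mu}+\nu\sum_{|\beta|\le2}|\D^\beta v|_{n,\mu}+|\nabla q|_{n,\mu}.$$
With $\la\alpha=1+|\alpha|$ and a small $\sigma>0$, the analytic norms are
\begin{align*}
\|f\|_{\mathcal Y}&=\sum_\alpha\sigma^{|\alpha|}\Big(\la\alpha^6|f_\alpha|_{0,\la\alpha}+\la\alpha^5|f_\alpha|_{1,\la\alpha}\Big),\\
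\|(v,q)\|_{\mathcal X}&=\sum_\alpha\sigma^{|\alpha|}\Big(\la\alpha^6[v_\alpha,q_\alpha]_{0,\la\alpha}+\la\alpha^5[v_\alpha,q_\alpha]_{1,\la\alpha}\Big).
\end{align*}
The Banach space $\mathcal X$ consists of the pairs of finite norm with $(v_\alpha,q_\alpha)\in\cE$ for all $\alpha$. We write $\|v\|_{\mathcal X}$ when the pressure plays no role.

\bigskip\noindent
Three elementary facts will be used repeatedly.

\emph{Multipliers.} If $A(\theta,x)$ is analytic near $\{0\}\times\TT^3$, its Taylor coefficients in $\theta$ satisfy $\|A_\beta\|_{C^1}\le C^{|\beta|+1}$. Moreover $\la{\alpha+\beta}\le\la\alpha\la\beta$, and our norms decrease with $\mu$. So, for small $\sigma$, multiplication of a component of the series $\sum f_\alpha\theta^\alpha$ by $A$ is bounded for each of the two sums in $\|\cdot\|_{\mathcal Y}$. The bound is $O(\sigma)$ if $A(0,\cdot)=0$.

\emph{Hardy's inequality in time.} If $v|_{t=0}=0$, then
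\begin{equation}\label{hardy}
|v/t|_{n,\mu}+\mu\,|t^{-1/2}v|_{n,\mu}\lesssim|\dt v|_{n,\mu}.
\end{equation}
This holds at each fixed $x$: integrate $t^{-a}e^{-2\mu\sqrt t}\,\dt|v|^2$ by parts, for $a=1$ and $a=1/2$, and use the Cauchy-Schwarz inequality. In particular $e^{-\mu\sqrt t}\dt v$ controls $\dt(e^{-\mu\sqrt t}v)$ in $L^2(0,T)$.

\emph{Poincar\'e's inequality on shells.} Let $\Sigma_s=\{x'\in\KK:s/2<\max(x_1,x_2)<s\}$ and $\nabla'=(\D_1,\D_2)$. If $h$ vanishes on one of the two sides of $\KK$, then
\begin{equation}\label{poinc}
\|h\|_{L^2(\Sigma_s)}\lesssim s\,\|\nabla'h\|_{L^2(\Sigma_s)} .
\end{equation}
If $h$ vanishes on both sides, this also applies to $\D_1h$ and to $\D_2h$.

\section{The Stokes problem}\label{secStokes}

In this section we estimate the solution $(v,q)\in\cE$ of
\begin{equation}\label{stokes}
\dt v-\nu\Delta v+\nabla q=f .
\end{equation}
We will also consider this problem in the plane quadrant $\KK$. The letter $O$ stands for $\Omega$ or $\KK$.

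\subsection{Stationary estimates}

We use two known results. The first is due to Kellogg and Osborn \cite{KO} and to Dauge \cite{Da}. In a square or a cube, a solution $w\in H^1_0$ of $-\Delta w+\nabla p=F\in L^2$, $\Div w=g\in H^1_0$, satisfies $\|w\|_{H^2}+\|\nabla p\|_{L^2}\lesssim\|F\|_{L^2}+\|\nabla g\|_{L^2}$. It is localized in the usual way: one cuts off $w$ and $p-\bar p$, where $\bar p$ is a local mean, and bounds $p-\bar p$ by Ne\v cas' inequality. Thus, if $\Div w=0$, $w|_{\D O}=0$, and $B$ is a cube of side $h\le1$ centered in $\overline O$,
\begin{equation}\label{H2}
\|\nabla^2w\|_{L^2(B\cap O)}\lesssim\big\||F|+h^{-1}|\nabla w|+h^{-2}|w|\big\|_{L^2(2B\cap O)} .
\end{equation}
In particular \eqref{stokes} has a unique solution in $\cE$ for each $f\in L^2((0,T)\times O)$.

The second result is Kondrat'ev's theorem \cite{Ko}, for the Stokes system in a right angle \cite[\S5.1]{KMR}. If $(w,p)\in H^2\times H^1$ solves $-\Delta w+\nabla p=F$, $\Div w=0$ in $(0,2)^2$, with $w=0$ on the two sides through the origin and $F/|x|\in L^2$, then
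\begin{equation}\label{kond}
\Big\|\frac{|\nabla^2w|+|\nabla p|}{|x|}\Big\|_{L^2((0,1)^2)}\lesssim\Big\|\frac F{|x|}\Big\|_{L^2((0,2)^2)}+\|w\|_{H^2((0,2)^2)} .
\end{equation}
Let us check its spectral hypothesis. The exponents $\zeta$ of the homogeneous velocities are the nonzero roots of $\sin(\pi\zeta/2)=\pm\zeta$, and we must examine the strip $1\le\operatorname{Re}\zeta\le2$. For $\zeta=a+i\tau$ the equation reads
$$\sin(\pi a/2)\cosh(\pi\tau/2)=\pm a,\qquad\cos(\pi a/2)\sinh(\pi\tau/2)=\pm\tau .$$
If $1\le a\le2$, the first relation forces the sign $+$, the second then gives $\tau=0$, and so $\zeta=1$. This root is simple and corresponds to a constant pressure, which does not affect \eqref{kond}.

\subsection{Weighted estimates}

Let $m_R(s)=(1+s/R)^{-2/3}$. We consider the weights
$$W^j_{R,L}=m_R(\rho_j)\,(1+|b|/L)^{-5/3}\ \text{ on }\Omega,\qquad W_{R,d}=\frac{m_R(|x|)}{|x|+d}\ \text{ on }\KK\quad(d>0).$$
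The first family describes the norm $|\cdot|_{0,\mu}$:
\begin{equation}\label{equiv}
|f|_{0,\mu}\approx\sup_{j,R,L}\ (\e RL^3)^{-1/2}\,\|e^{-\mu\sqrt t}\,W^j_{R,L}f\|_{L^2((0,T)\times\Omega)} .
\end{equation}
To bound the right side, cut $\Omega$ into dyadic pieces on which $R+\rho_j\approx R'$ and $L+|b|\approx L'$, and use
$$\sum_{R'\ge R,\ L'\ge L}(R/R')^{2/3}(L/L')^{5/3}(\e R'L'^3)^{1/2}\lesssim(\e RL^3)^{1/2}.$$
To bound the left side, cut $Q^j_{R,L}$ into dyadic pieces on which $r\approx L'\in[\e,L]$. On such a piece $W^j_{\min(R,L'),L'}\approx1$, and $\sum_{L'\le L}(\e RL')^{1/2}\lesssim(\e RL)^{1/2}$.

Let $\Pi$ be the orthogonal projection of $L^2(O)$ onto gradients.

\begin{lemma}\label{proj}
For each of the above weights, $\|W\Pi f\|_{L^2}\le A\|Wf\|_{L^2}$, with an absolute constant $A$.
\end{lemma}

\begin{proof}
Let $n$ be the dimension, and extend $f$ by the reflections in the walls. Then $\Pi$ becomes the Calder\'on-Zygmund operator $\nabla\Delta^{-1}\Div$ on $\TT^3$ or $\RR^2$. Its kernel $\Gamma$ is even, and $|\nabla\Gamma(y)|\lesssim|y|^{-n-1}$. The function $m_R(\rho_j)^2$ is an $A_2$ weight, uniformly in $R$, because the edges have codimension $2>4/3$. So $\Pi$ is bounded with the weight $m_R(\rho_j)$, see \cite[Ch.~V]{St}. This settles the duct, where $|b|\approx1$.

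In the other cases, split space into dyadic shells according to the distance to the vertices. Consider the block of $W\Pi W^{-1}$ which maps the shell $s'$ to the shell $s$. If $s\approx s'$ it is bounded, since the remaining factors of $W$ are essentially constant there. Otherwise we use that the extended field is odd about each vertex. Measuring $x$ and $y$ from the vertex inside the smaller shell, we may replace the kernel by
$$\tfrac12\big(\Gamma(x-y)-\Gamma(x+y)\big)=O\Big(\frac{\min(s,s')}{\max(s,s')^{n+1}}\Big).$$
Let $W(s)$ be the number obtained on replacing $\rho_j$, $|b|$ and $|x|$ by $s$ in the definition of $W$. The $L^2$ norm of $W^{\pm1}$ on the shell $s$ is $O(s^{n/2}W(s)^{\pm1})$. With $\kappa=\min(s,s')/\max(s,s')$, the block therefore has norm
$$O\big(\kappa^{1+n/2}\,W(s)/W(s')\big).$$
The quotient $W(s)/W(s')$ is at most $\kappa^{-7/3}$ if $n=3$, and at most $\kappa^{-5/3}$ if $n=2$. In both cases the norm is $O(\kappa^{1/6})$, and Schur's test concludes.
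\end{proof}

The next lemma takes the no-slip condition into account. Here $\|\cdot\|$ is the norm of $L^2(O)$.

\begin{lemma}\label{resolvent}
Let $W>0$ be bounded, satisfy the conclusion of Lemma \ref{proj}, and satisfy $|\nabla W|\le W/d_0$ for some $d_0\in(0,1]$. There is an absolute constant $\eta\in(0,1)$ such that, if $\operatorname{Re}\lambda>0$ and $h:=(\nu/|\lambda|)^{1/2}\le\eta d_0$, the solution of
$$\lambda w-\nu\Delta w+\nabla p=f\in L^2(O),\qquad\Div w=0,\qquad w|_{\D O}=0$$
satisfies
$$|\lambda|\big(\|Ww\|+h\|W\nabla w\|\big)+\nu\|W\nabla^2w\|+\|W\nabla p\|\lesssim\|Wf\| .$$
\end{lemma}

\begin{proof}
Put $N=\|Ww\|+h\|W\nabla w\|$ and $B=\|Wf\|/|\lambda|$. The weight is essentially constant on cubes of side $d_0$. Summing \eqref{H2}, with $F=(f-\lambda w)/\nu$, gives
\begin{equation}\label{loc}
h^2\|W\nabla^2w\|\lesssim N+B .
\end{equation}
Since $\nabla p$ can be read from the equation, it suffices to prove $N\lesssim B$.

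Let $\nabla\varphi=\Pi(W^2w)$. By duality, $\|W^{-1}\nabla\varphi\|\le A\|Ww\|$. Moreover $\Delta\varphi=\nabla(W^2)\cdot w$, with the homogeneous Neumann condition. Even reflection and the interior estimate on balls of radius $d_0$ give $\|W^{-1}\nabla^2\varphi\|\lesssim N/d_0$. By the trace inequality, at the scales $d_0$ and $h$ respectively,
$$\|W^{-1}\nabla\varphi\|_{L^2(\D O)}\lesssim d_0^{-1/2}N,\qquad\|W\nabla w\|_{L^2(\D O)}\lesssim h^{-3/2}(N+B).$$
As $w$ is divergence free and vanishes on $\D O$, we have $\la{w,\nabla\varphi}=\la{\nabla w,\nabla^2\varphi}=0$. Hence
$$\la{\nabla p,W^2w}=\la{\nabla p,\nabla\varphi}=\la{f,\nabla\varphi}+\nu\int_{\D O}\D_nw\cdot\nabla\bar\varphi .$$
Now test the equation with $W^2w$. Since $\nu=|\lambda|h^2$ and $\operatorname{Re}\lambda>0$,
$$|\lambda|N^2\lesssim\big|\lambda\|Ww\|^2+\nu\|W\nabla w\|^2\big|
\lesssim|\lambda|\Big(BN+\frac h{d_0}N^2+\Big(\frac h{d_0}\Big)^{1/2}(N+B)N\Big).$$
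For small $\eta$ this gives $N\lesssim B$.
\end{proof}

\begin{lemma}\label{evolution}
Let $\e\le R\le L\le1$. Let $\omega=W^j_{R,L}$ if $O=\Omega$, and $\omega=m_R(|x|)/|x|$ if $O=\KK$. The solution of \eqref{stokes} satisfies, in the norm of $L^2((0,T)\times O)$,
$$\big\|e^{-\mu\sqrt t}\,\omega\,(|\dt v|+\nu|\nabla^2v|+|\nabla q|)\big\|\lesssim\|e^{-\mu\sqrt t}\,\omega f\| .$$
If $O=\Omega$, the same bound holds for $\nu|v|+\nu|\nabla v|$.
\end{lemma}

\begin{proof}
We first prove the corresponding resolvent estimate on a line $\operatorname{Re}\lambda=\lambda_0$, with $\lambda_0$ a large absolute constant. There $h\le\e\lambda_0^{-1/2}$. If $O=\Omega$, then $|\nabla\omega|\lesssim\omega/\e$, and Lemma \ref{resolvent} applies directly.

If $O=\KK$, take $d=2h/\eta\le R$ and apply Lemma \ref{resolvent} to $W=W_{R,d}\le\omega$, with $d_0=d/2$. This gives the estimate outside the square $(0,d)^2$, where $W\approx\omega$. On $D=(0,2d)^2$ we have $W\approx1/d$ and $\omega\approx1/|x|$. By \eqref{poinc},
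$$|\lambda|\,\big\|w/|x|\big\|_{L^2(D)}\lesssim|\lambda|\,\|\nabla w\|_{L^2(D)}\lesssim|\lambda|\,h\,\|W\nabla w\|\lesssim\|\omega f\| .$$
We then apply \eqref{kond}, rescaled to $D$, with $F=(f-\lambda w)/\nu$. After multiplication by $\nu$, its last term becomes
$$\nu d^{-1}\big\||\nabla^2w|+d^{-1}|\nabla w|+d^{-2}|w|\big\|_{L^2(D)}\lesssim\|Wf\| .$$
This completes the resolvent estimate.

Given $T'\le T$, replace $f$ by zero for $t>T'$, which does not change the solution on $(0,T')$. The Laplace transform and Plancherel's theorem give the lemma on $(0,T')$ for $\mu=0$. The case $\mu>0$ follows, because $e^{-2\mu\sqrt t}\mathbf 1_{(0,T)}$ is a positive superposition of the functions $\mathbf 1_{(0,T')}$.
\end{proof}

\subsection{The cross flow near an edge}

The three-dimensional projection $\Pi$ is not bounded with the stronger weight $m_R(\rho_j)/\rho_j$, since the component along the edge is not small. We obtain the smallness of the cross flow one section at a time, at the price of one derivative of the whole field.

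\begin{proposition}\label{morrey}
Let $(v,q)$ solve \eqref{stokes} in $\Omega$, with $(v_\beta,q_\beta)\in\cE$ for $|\beta|\le1$. Then
\begin{equation}\label{two}
[v,q]_{0,\mu}\lesssim|f|_{0,\mu},\qquad[v,q]_{1,\mu}\lesssim|f|_{1,\mu}+\sum_{|\beta|\le1}[v_\beta,q_\beta]_{0,\mu}.
\end{equation}
\end{proposition}

\begin{proof}
The first bound follows from Lemma \ref{evolution} and \eqref{equiv}. For the second, the part of $G_j$ where $\rho_j\gtrsim r$ is controlled by the last sum in \eqref{two}. By symmetry, it remains to treat $j=3$ near the edge $x'=0$.

Fix $x_3$ with $\ell:=b_3(x_3)\ge\e$, and let $D=(0,\ell)^2$. The section $D\times\{x_3\}$ lies in $G_3$, and $r\approx\ell$ on it. We need an estimate on $D/2=(0,\ell/2)^2$. Fix $R\in[\e,1]$, and denote by $\|\cdot\|$ the norm of $L^2((0,T)\times D)$ after multiplication by $e^{-\mu\sqrt t}m_R(\rho)$, where $\rho=|x'|\approx\rho_3$. Put
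$$N=\frac1\ell\sum_{|\beta|\le1}\Big(|\dt v_\beta|+\nu\sum_{|\beta'|\le2}|\D^{\beta'}v_\beta|+|\nabla q_\beta|\Big).$$

\emph{Step 1: lower order and axial derivatives.} Let $h=\D^\beta v_i$, where $|\beta|\le1$, or $|\beta|=2$ and $\beta_3\ge1$. From
$$\D_3v=\ell^{-1}Z_3v,\qquad\D_3^2v=\ell^{-1}(\D_3Z_3v-b_3'\D_3v)$$
we get $\nu|\nabla'h|\lesssim N$. The function $h$ vanishes on at least one side of $\KK$. By \eqref{poinc},
\begin{equation}\label{axial}
\nu\|h/\rho\|+\nu\|Z_kh/\rho\|\lesssim\nu\|\nabla'h\|\lesssim\|N\|,\qquad k=1,2 .
\end{equation}

\emph{Step 2: a plane Stokes system.} Let $(V,P)$ be either $(v',q)$ or $((\cZ_kv)',Z_kq)$ with $k=1,2$, and put
$$F=\dt V-\nu(\D_1^2+\D_2^2)V+\nabla'P .$$
We claim that
\begin{equation}\label{slice}
\big\|\mathbf 1_{D/2}\,\rho^{-1}(|\dt V|+\nu|\nabla'^2V|+|\nabla'P|)\big\|\lesssim\|F/\rho\|+\|N\| .
\end{equation}
Let $g=\D_3v_3=\ell^{-1}(\cZ_3v)_3$. The plane divergence of $V$ is $-g$ in the first case and $-\D_k(b_kg)$ in the second. Accordingly we set
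$$H=e_1\,x_1\int_0^1g(sx_1,x_2)\,ds,\qquad\text{or}\qquad H=e_k\,b_k\,g .$$
Then $V+H$ is divergence free in $D$ and vanishes on both sides of $\KK$. Since $m_R$ is decreasing, the averaging $h\mapsto\int_0^1|h(sx_1,x_2)|\,ds$ has norm at most $2$ for $\|\cdot\|$. Together with \eqref{poinc}, applied to $g$ and $\nabla'g$, this gives
\begin{equation}\label{H}
\big\|\rho^{-1}(|\dt H|+\nu|\nabla'^2H|)\big\|\lesssim\|\dt g\|+\nu\|\nabla'^2g\|\lesssim\|N\| .
\end{equation}
Write $V+H=\nabla^\perp\psi$, with $\psi$ vanishing on both sides. Let $\chi$ be a cut-off at the scale $\ell$, equal to $1$ on $D/2$ and supported in $[0,\ell)^2$. Let $\bar P$ be the mean of $P$ on $\Sigma_\ell$. The pair $(\nabla^\perp(\chi\psi),\chi(P-\bar P))$ solves \eqref{stokes} in $\KK$. Its source is
$$\chi\big(F+\dt H-\nu(\D_1^2+\D_2^2)H\big)$$
plus terms which contain derivatives of $\chi$. These terms are supported in $\Sigma_\ell$, where $\rho\approx\ell$ and $m_R$ is essentially constant. By \eqref{poinc} and the Poincar\'e inequality for $P-\bar P$, their norm in $L^2(\Sigma_\ell)$ is bounded by that of
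$$|\dt(V+H)|+\nu|\nabla'^2(V+H)|+|\nabla'P| .$$
After division by $\rho$ they thus contribute $O(\|N\|)$, by \eqref{H} and the definition of $N$. Now \eqref{slice} follows from Lemma \ref{evolution} and \eqref{H}.

\emph{Step 3: conclusion.} For $V=v'$ we have $F=f'+\nu\D_3^2v'$, and \eqref{axial} applies to the last term. For $V=(\cZ_kv)'$, the terms of order one in $\theta$ in \eqref{conj} give
$$F=(\cZ_kf)'+\nu\D_3^2(\cZ_kv)'+O\Big(|\nabla'q|+\nu\sum_{|\beta|\le2}|\D^\beta v'|\Big).$$
We divide by $\rho$. The second term is bounded by \eqref{axial}. The third one is bounded on $D/2$ by \eqref{axial} and the case $V=v'$, and on $\Sigma_\ell$ by $N$. Hence every function entering $[v,q]_{1,\mu}$ has norm on $D/2$ at most $C\|\tilde N\|$, where
$$\tilde N=N+\rho^{-1}(|f'|+|Z_1f'|+|Z_2f'|).$$
Extend $\tilde N$ by zero outside the sections $D$. Then $M_\mu(\tilde N)$ is bounded by the right side of the second inequality in \eqref{two}.

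For each $j$, the set $Q^j_{R,L}\cap G_3$ is contained in $\{b_1,b_2\le2R,\ b_3\le L\}$, where $m_R(\rho_3)\approx1$. We square the sectional estimate, integrate over $\e\le b_3\le L$, and cut the right side into dyadic pieces $R+\rho\approx R'\lesssim L$. Since
$$\sum_{R'\ge R}(R/R')^{2/3}(\e R'L)^{1/2}\lesssim(\e RL)^{1/2},$$
the proposition follows.
\end{proof}

\subsection{Analytic estimates}

\begin{proposition}\label{analytic}
If $\sigma$ is small enough, the solution of \eqref{stokes} in $\Omega$ satisfies $\|(v,q)\|_{\mathcal X}\le C_\sigma\|f\|_{\mathcal Y}$.
\end{proposition}

\begin{proof}
We first check that $(v_\alpha,q_\alpha)\in\cE$. Since all $f_\alpha$ are in $L^2$, the map $\theta\mapsto\cT_\theta f$ is smooth with values in $L^2$. The operator acting on $(\tilde v,\tilde q)$ in \eqref{conj} maps $\cE$ to $L^2$ and depends smoothly on $\theta$. It is invertible at $\theta=0$, hence for small real $\theta$. So $\theta\mapsto(\cT_\theta v,q\circ\Psi_\theta)$ is smooth near $0$ with values in $\cE$.

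By \eqref{conj}, $(v_\alpha,q_\alpha)$ solves \eqref{stokes} with the source $f_\alpha$ plus terms which involve only indices of smaller length. By Proposition \ref{morrey} and induction on $|\alpha|$, all the numbers $[v_\alpha,q_\alpha]_{0,\la\alpha}$ are finite, and then so are all the $[v_\alpha,q_\alpha]_{1,\la\alpha}$. Let $X_0^n$ and $X_1^n$ be the two sums in $\|(v,q)\|_{\mathcal X}$, restricted to $|\alpha|\le n$. Since $A_i$ and $B_{i\beta}$ vanish at $\theta=0$, \eqref{two} and the multiplier bound give
$$X^n_0\le C\big(\|f\|_{\mathcal Y}+\sigma X^n_0\big),\qquad X^n_1\le C\big(\|f\|_{\mathcal Y}+\sigma X^n_1+\sigma^{-1}X_0^{n+1}\big),$$
with $C$ independent of $\sigma$ and $n$. For the last term we used that $\cZ_jv_\alpha=(\alpha_j+1)v_{\alpha+e_j}$, that $X_0^n$ carries one more power of $\la\alpha$ than $X_1^n$, and that raising $\mu$ by $1$ costs at most a factor $e$. It remains to take $C\sigma\le1/2$ and let $n\to\infty$.
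\end{proof}

\section{Asymptotic expansions}

We look for the solution in the form
\begin{equation}\label{ansatz}
u^\nu=U+t^{-\gamma}z,\qquad p^\nu=p^0+t^{-\gamma}q,\qquad(z,q)\in\mathcal X .
\end{equation}
Here $U$ is the Euler flow corrected by explicit linear layers, and $z$ contains the nonlinear part of the layers. The small exponent $\gamma\in(0,1/8]$ allows for the initial layer.

\subsection{Construction of the approximate solution}

We write $g=\cO(h)$ if $|Z^\alpha g|\le C^{|\alpha|+1}\alpha!\,h$ for all $\alpha$, with $C$ independent of $\nu,t,x$. Such bounds can be multiplied. An analytic function on $\TT^3$ is $\cO(1)$, and $u^0_i$, $\dt u^0_i$, $\D_j^2u^0_i$ are $b_i$ times such a function. We put $E_j=e^{-b_j/(8\e)}$ and $E=E_1+E_2+E_3$.

For $0<x<\pi$, let $s=\tan(x/2)$, $\delta=\e\sqrt t$, and
$$\Phi(t,x)=2\,\Theta(t,s)\,e^{-s/\e},\qquad\Theta(t,s)=\int_0^s\erfc(y/\delta)\,dy .$$
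As $\D_x=\frac12(1+s^2)\D_s$, the derivative $\Phi'=\D_x\Phi$ is
$$\Phi'=(1+s^2)\,(\D_s\Theta-\Theta/\e)\,e^{-s/\e}.$$
Thus $\Phi(t,0)=0$, $\Phi'(t,0)=1$, and $\Phi$ vanishes to infinite order at $x=\pi$. We have
$$\Big(\dt-\frac\nu4\D_s^2\Big)\Theta=\frac\e{2\sqrt{\pi t}},\qquad|\Theta|\lesssim\min(|s|,\delta),\qquad|\D_s^n\Theta|\lesssim\delta^{1-n}e^{-c|s|^2/\delta^2}\quad(n=1,2,3),$$
also for complex $s$ with $|\arg s|\le1/2$. Since $\sin x\,\D_x=s\D_s$, we may replace $s$ by $se^\theta$, $|\theta|\le1/2$, and use Cauchy's estimates in $\theta$. In a walled variable $x_j$ this gives
\begin{equation}\label{Phi}
\begin{gathered}
\Phi/b_j=\cO(E_j),\qquad\Phi'=\cO(E_j),\qquad\Phi''=\cO(E_j/\delta),\\
(\dt-\nu\D_j^2)\Phi=\cO(\e t^{-1/2}E_j),\qquad(\dt-\nu\D_j^2)\Phi'=\cO(t^{-1/2}E_j).
\end{gathered}
\end{equation}
The same formulas show that
\begin{equation}\label{PhiL2}
\|\Phi/b_j\|_{L^2(0,\pi)}+\|\Phi'\|_{L^2(0,\pi)}+\delta\|\Phi''\|_{L^2(0,\pi)}\lesssim\delta^{1/2}.
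\end{equation}

Define two operators on functions of one variable:
\begin{align*}
S^0g&=g-g(0)\,\Phi'(t,x)-g(\pi)\,\Phi'(t,\pi-x),\\
S^1g&=g-g'(0)\,\Phi(t,x)+g'(\pi)\,\Phi(t,\pi-x).
\end{align*}
Then $(S^1g)'=S^0(g')$. The function $S^0g$ vanishes at both ends, and so does $S^1g$ if $g$ does. Let $S^0_j,S^1_j$ act in $x_j$, and be the identity in a periodic direction. We set
$$U_i=S^1_i\prod_{j\ne i}S^0_j\ u^0_i .$$
Then $U|_{\D\Omega}=0$ and $\Div U=S_1^0S_2^0S_3^0\Div u^0=0$. By \eqref{Phi} and \eqref{PhiL2},
\begin{equation}\label{U}
\frac{U_i}{b_i}=\cO(1),\qquad\frac{U_i-u^0_i}{b_i}=\cO(E),\qquad\|U-u^0\|_{L^2(\Omega)}+\delta\|\nabla U\|_{L^2(\Omega)}\lesssim\delta^{1/2}.
\end{equation}

\subsection{Remainders}

We now fix $\sigma>0$ small enough for Proposition \ref{analytic}, for the multipliers in \eqref{conjNL}, and with respect to the constants in the bounds $\cO(\cdot)$ of this section. None of these depends on $\gamma$. Implicit constants may from now on depend on $\sigma$ and $u_0$.

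\begin{proposition}\label{residual}
The error $F=\dt U-\nu\Delta U+U\cdot\nabla U+\nabla p^0$ satisfies $\|t^\gamma F\|_{\mathcal Y}\le C_\gamma T^{\gamma/2}$.
\end{proposition}

\begin{proof}
We subtract the Euler equation. Since $U\cdot\nabla=\sum_j(U_j/b_j)Z_j$, \eqref{U} gives $U\cdot\nabla U_i-u^0\cdot\nabla u_i^0=\cO(b_iE)$. The terms in which $\dt$ falls on $u^0$ also leave $\cO(b_iE)$.

The remaining terms are obtained from $U_i$ by replacing one of the operators $S_j$ by $(\dt S_j)-\nu\D_j^2S_j$. By \eqref{Phi}, the result is $\cO(b_i(\nu+t^{-1/2}E_j))$ if $j\ne i$. If $j=i$, it is $\cO(\nu b_i)$ plus a term which is $\cO(\e t^{-1/2}E_i)$. For a walled direction $k\ne i$, this term still contains the operator $S^0_k$. So it vanishes for $x_k=0,\pi$, and applying $\D_k$ to it costs $1/\delta$. It therefore gains the factor
$$\min(1,b_k/\delta)\le t^{-\gamma/2}\min(1,b_k/\e)^\gamma .$$
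Altogether,
$$t^\gamma F_i=\cO\Big(t^{-(1-\gamma)/2}\Big(b_i(\nu+E)+\e E_i\min_{k\ne i}\min(1,b_k/\e)^\gamma\Big)\Big).$$
The spatial factor, divided by $r$, is $O(\nu+E)$. Divided by $\rho_j$ with $j\ne i$, it is
$$O\big(\nu+E+\mathbf 1_{\{\rho_j<\e\}}(\e/\rho_j)^{1-\gamma}\big).$$
These functions have $L^2$ norm at most $C_\gamma(\e RL)^{1/2}$ on each set $Q^l_{R,L}$. It remains to integrate $t^{\gamma-1}$ over $(0,T)$ and to sum over $\alpha$.
\end{proof}

To treat the transport terms we need the quotients $v_j/b_j$, in $L^2$ for high derivatives and in $L^\infty$ for low ones. Put
\begin{align*}
\cN_2(v)&=\sum_\alpha\sigma^{|\alpha|}\la\alpha^6\Big(\sum_jM_{\la\alpha}\Big(\frac{v_{\alpha,j}}{b_j\sqrt t}\Big)+\la\alpha\Big|\frac{v_\alpha}{\sqrt t}\Big|_{0,\la\alpha}+\Big|\frac{v_\alpha}{\sqrt t}\Big|_{1,\la\alpha}\Big),\\
\cN_\infty(v)&=\sum_\alpha\sigma^{|\alpha|}\la\alpha^2\sum_j\big\|e^{-\la\alpha\sqrt t}\,v_{\alpha,j}/b_j\big\|_{L^\infty((0,T)\times(\Omega\setminus G_0))}.
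\end{align*}

\begin{lemma}\label{quot}
We have $\cN_2(v)+\cN_\infty(v)\lesssim\|v\|_{\mathcal X}$.
\end{lemma}

\begin{proof}
We prove two inequalities for a pair $(v,q)$ whose coefficients $(v_\beta,q_\beta)$ belong to $\cE$:
\begin{align}
M_\mu\Big(\frac{v_j}{b_j\sqrt t}\Big)&\lesssim\Big|\frac v{\sqrt t}\Big|_{1,\mu}+\sum_{|\beta|\le1}\Big|\frac{v_\beta}{\sqrt t}\Big|_{0,\mu}+[v,q]_{0,\mu},\label{q2}\\
e^{-\mu\sqrt t}\,\frac{|v_j|}{b_j}&\lesssim K_3\quad\text{outside }G_0,\qquad K_p:=\sum_{|\beta|\le p}\sum_{n=0,1}[v_\beta,q_\beta]_{n,\mu}.\label{qinf}
\end{align}
The lemma follows on applying them to each $(v_\alpha,q_\alpha)$ with $\mu=\la\alpha$. Indeed, each additional derivative costs one power of $\la\alpha$, and \eqref{hardy} gains one.

Outside $G_0$ we may assume by symmetry that $x_1\le x_2\le x_3\le\pi/2$ and $b_3\ge\e$. (In the duct, $x_1\le x_2\le\pi/2$ and $x_3$ is arbitrary.) This region lies in $G_3$, and there $\rho_3\approx b_2$ and $r\approx b_3$. Incompressibility reads
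\begin{equation}\label{div}
\D_1v_1=-\frac{Z_2v_2}{b_2}-\frac{Z_3v_3}{b_3}.
\end{equation}

\emph{Proof of \eqref{q2}.} In this region, $v_2/b_2$ and $v_3/b_3$ are directly controlled. For $v_1/b_1$ we use \eqref{div} and Hardy's inequality in $x_1$, noting that both the region and the sets $Q^l_{R,L}$ are stable when $x_1$ decreases. The set $G_0$ is a union of cubes of side $\approx\e$, and $v$ vanishes on three adjacent faces of each. Hardy's inequality, interpolation and Poincar\'e's inequality give, in $L^2(G_0)$,
$$\frac\e{\sqrt t}\|v_j/b_j\|\lesssim\frac\e{\sqrt t}\|\nabla v\|\lesssim\|v/t\|+\nu\|\nabla^2v\| .$$
Since $r\approx\e$ on $G_0$, \eqref{hardy} bounds this contribution by $[v,q]_{0,\mu}$.

\emph{Proof of \eqref{qinf}.} Let $x$ be a point of the above region, and put $s=x_2$. Let $I_x=(x_3,3x_3/2)$ in the cube, and $I_x=(x_3,x_3+1)$ in the duct. The set $\Sigma_s\times I_x$ lies in $G_3\cap Q^3_{R,L}$ for some $R\approx\max(s,\e)$ and $L\approx b_3(x)\approx|I_x|$. Let $g$ be either $e^{-\mu\sqrt t}v_2/s$ or $e^{-\mu\sqrt t}v_3/L$, and let $h$ be one of $g$, $Z_2g$, $Z_3g$, $Z_2Z_3g$. In the norm of $L^2((0,T)\times\Sigma_s\times I_x)$, \eqref{hardy} and \eqref{poinc} give
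$$\|h\|+\|\dt h\|+\e^2\|\nabla'^2h\|\lesssim(\e RL)^{1/2}K_2,\qquad\|h\|\lesssim s^2\|\nabla'^2h\| .$$
On the box $B=(0,s)\times(s/2,s)\times I_x$, since $h|_{t=0}=0$, the parabolic trace inequalities give
$$\sup_t\|h(t)\|^2_{L^2(B)}\lesssim\|\dt h\|\,\|h\|,\qquad\sup_t\|\D_1h(t)\|_{L^2(B)}^2\lesssim\|\dt h\|\,\|\nabla'^2h\| .$$
We use the one-dimensional Sobolev inequality in the second and third variables, and $|h|^2\le2\int_0^s|h\,\D_1h|$ in the first one. This yields
$$|g(t,x)|^2\lesssim\frac1{sL}\sum_h\|\dt h\|\,\big(\|h\|\,\|\nabla'^2h\|\big)^{1/2}
\lesssim\frac{\e RL}{sL}\min\Big(\frac1\e,\frac s{\e^2}\Big)K_2^2\lesssim K_2^2 .$$
So \eqref{qinf} holds for $j=2,3$, even with $K_2$. Applying this to $\cZ_2v$ and $\cZ_3v$, we get from \eqref{div} that $e^{-\mu\sqrt t}|\D_1v_1|\lesssim K_3$ in the region. Integration in $x_1$ gives the case $j=1$.
\end{proof}

\begin{proposition}\label{bilinear}
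For $u,v$ in $\mathcal X$,
$$\|v/t\|_{\mathcal Y}+\|t^{-1/2}(U\cdot\nabla v+v\cdot\nabla U)\|_{\mathcal Y}\lesssim\|v\|_{\mathcal X},\qquad
\|t^{-1/4}\,u\cdot\nabla v\|_{\mathcal Y}\lesssim\|u\|_{\mathcal X}\|v\|_{\mathcal X}.$$
\end{proposition}

\begin{proof}
The bound for $v/t$ is \eqref{hardy}. Consider $u\cdot\nabla v$. By \eqref{conjNL} and the multiplier bound, it suffices to estimate, as $i$-th components of coefficients of index $\alpha+\beta$, the products
$$u_{\alpha,j}\,\D_jv_{\beta,i}=\frac{u_{\alpha,j}}{b_j}\,Z_jv_{\beta,i},\qquad u_{\alpha,j}\,v_{\beta,i}=\frac{u_{\alpha,j}}{b_j}\,b_jv_{\beta,i}.$$
The weights $\sigma^{|\alpha|}e^{-\la\alpha\sqrt t}$ are multiplicative up to a constant. By \eqref{shift}, each field $Z_k$ applied to a factor costs one power of $\la\alpha$ or $\la\beta$. In $\mathcal Y$, the norm $|\cdot|_0$ comes with $\la{\alpha+\beta}^6$. The norm $|\cdot|_1$ comes with $\la{\alpha+\beta}^5$ and contains at most one $Z_k$.

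\emph{Outside $G_0$.} If $|\alpha|\ge|\beta|$, then $\la{\alpha+\beta}\le2\la\alpha$. We take the first factor in $M_{\la\alpha}$, with at most six powers of $\la\alpha$. We take the second factor, divided by $b_i$, in $L^\infty$, with at most two powers of $\la\beta$. This is enough because $b_i\le r$, and $b_i\le\rho_l$ for $l\ne i$. If $|\alpha|<|\beta|$, we take the first factor in $L^\infty$, with at most one power of $\la\alpha$. We take the second one in $|\cdot|_0$ with seven powers of $\la\beta$, or in $|\cdot|_1$ with six. The contribution to $\|t^{-1/2}u\cdot\nabla v\|_{\mathcal Y}$ is thus at most a constant times
$$\cN_2(u)\,\cN_\infty(v)+\cN_\infty(u)\,\cN_2(v),$$
and Lemma \ref{quot} applies.

\emph{In $G_0$.} Only the norm $|\cdot|_0$ sees this set. Near each vertex, write
$$e^{-\la\alpha\sqrt t}u_\alpha=\e\,\tilde u(t,x/\e),\qquad e^{-\la\beta\sqrt t}v_\beta=\e\,\tilde v(t,x/\e).$$
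On the rescaled cube, the norms of $\tilde u$ and $\tilde v$ in $H^1_tL^2\cap L^2_tH^2$ are bounded by the corresponding norms $[\,\cdot\,]_0$. The quantity to be estimated is at most a constant times
$$\|t^{-1/4}\tilde u\|_{L^2_tL^\infty}\|\tilde v\|_{L^\infty_tH^1}\lesssim\|\tilde u/t\|_{L^2_tL^2}^{1/4}\,\|\tilde u\|_{L^2_tH^2}^{3/4}\,\|\tilde v\|_{H^1_tL^2\cap L^2_tH^2},$$
by Agmon's inequality. No derivative is lost here, so we can sum using $\la{\alpha+\beta}\le\la\alpha\la\beta$.

\emph{Terms with $U$.} By \eqref{U}, $|U_{\alpha,j}|\le C^{|\alpha|+1}b_j$ in the whole of $\Omega$. We argue as outside $G_0$, but always take the factor containing $U$ in $L^\infty$, with as many powers of its index as needed. This gives the bound $C\cN_2(v)$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{main}]
The pair \eqref{ansatz} solves the Navier-Stokes equations if
\begin{equation}\label{z}
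\dt z-\nu\Delta z+\nabla q=\gamma\,\frac zt-t^\gamma F-U\cdot\nabla z-z\cdot\nabla U-t^{-\gamma}z\cdot\nabla z .
\end{equation}
Let $\mathcal S(z)$ be the solution of \eqref{stokes} whose source is the right side of \eqref{z}. By Propositions \ref{analytic}, \ref{residual} and \ref{bilinear}, on the unit ball of $\mathcal X$ we have
$$\|\mathcal S(0)\|_{\mathcal X}\le C_\gamma T^{\gamma/2},\qquad
\|\mathcal S(z)-\mathcal S(\bar z)\|_{\mathcal X}\le C_*\big(\gamma+T^{1/8}\big)\|z-\bar z\|_{\mathcal X},$$
where $C_*$ does not depend on $\gamma\le1/8$, $T$ or $\nu$. We fix $\gamma$ with $C_*\gamma\le1/4$. We then fix $T$ with $C_*T^{1/8}\le1/4$ and $C_\gamma T^{\gamma/2}\le1/2$. For every $\nu\le1/4$, the map $\mathcal S$ is a contraction of the unit ball, so \eqref{z} has a solution with
\begin{equation}\label{bound}
\|(z,q)\|_{\mathcal X}\le1 .
\end{equation}

Taking $\alpha=0$ and $R=L=1$ in \eqref{bound}, we see that $\dt z$, $z/t$ and $\nu\Delta z$ are $O(\e^{1/2})$ in $L^2((0,T)\times\Omega)$. Hence
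$$\|z(t)\|_{L^2}^2\lesssim\e t,\qquad\nu\int_0^T\|\nabla z\|^2_{L^2}\frac{dt}t=-\int_0^T\la{z/t,\nu\Delta z}\,dt\lesssim\e .$$
So $t^{-\gamma}z$ contributes $O(\e t^{3/4})$ to the left side of \eqref{rate}. Together with \eqref{U}, this proves \eqref{rate}, and shows that $u^\nu(t)\to u_0$ in $L^2$ as $t\to0$. The bound \eqref{sup} follows from \eqref{U} and Lemma \ref{quot}.

The field $U$ is bounded and smooth for $t>0$, and $z\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$. So $u^\nu$ is a strong solution on $(0,T]$, and it belongs to the energy class and to the Serrin class $L^4(0,T;L^6)$. By weak-strong uniqueness, which needs no regularity of the boundary \cite[\S V.1]{So}, every Leray-Hopf solution with datum $u_0$ coincides with it on $[0,T]$.

Finally, suppose that $u_0$ does not vanish identically on $\D\Omega$. For small $t$, we have $|u^0|\ge c>0$ near a fixed piece of a face. As $U$ vanishes on the boundary and $|\nabla U|\lesssim1/\delta$, we have $|U|\le c/2$ within a distance $c'\delta$ of this piece. Therefore
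$$\|u^\nu(t)-u^0(t)\|_{L^2}\ge\e^{1/2}\big(c''t^{1/4}-Ct^{3/8}\big),$$
and the lower bound follows after decreasing $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
Fix $k$ and $I'$. For small $\nu$, the set $\{|x'|<\e k\}\times I'$ lies in $G_3\cap Q^3_{\e k,1}$. On it, $r\approx1$ and $\rho_3\lesssim\e k$. We read \eqref{bound} for $\alpha=0$ and $\alpha=e_3$ in the variables $(t,X,x_3)$. The functions $z_3$ and $z'/(\e k)$ have their derivatives $\dt$, $\nabla_X^2$ and $\D_3$ bounded by $Ck^{1/2}$ in $L^2$. The same bound holds for $\D_3q$ and $\nabla'q/(\e k)$.

With the explicit form of $U$, this shows that $(V^\nu,v^\nu)$ is bounded in $H^1_{loc}((0,T]\times\overline\KK\times I)$. A subsequence converges strongly in $L^2_{loc}$, and the limit vanishes on $\D\KK$. Integrating the bound on $\dt z$, and using \eqref{PhiL2} for $U-u^0$, gives \eqref{match}.

We pass to the limit in the third equation of \eqref{NS}, in the first two divided by $\e$, and in the divergence. The quadratic terms converge, and the terms $\nu\D_3^2$ tend to zero, in the sense of distributions. The field $\e^{-1}\nabla'p^\nu$ is a gradient in $X$. It is bounded in $L^2_{loc}$, because $\nabla'p^0=O(|x'|)$ by symmetry. Its weak limit is thus of the form $\nabla_X\mathcal P$. Since $\nabla_Xq=O(\e^2)$ in $L^2_{loc}$, the weak limit of $\D_3q$ does not depend on $X$. Its norm on $\{|X|<k\}$ is $O(k^{1/2})$ for every $k$, so it vanishes. Hence $\D_3p^\nu$ tends weakly to $\D_3p^0(t,0,0,x_3)$, and we obtain \eqref{edge}.
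\end{proof}

\begin{proof}[Proof of Corollary \ref{sheet}]
By uniqueness, the solution given by Theorem \ref{main} for the datum $(u'_0,0)$ is the plane Navier-Stokes flow $(u^\nu)'$. It converges to $(u^0)'$ in $C([0,T];L^2)$. For the datum $(u_0',v_0)$, the third component solves
$$\dt u_3^\nu+(u^\nu)'\cdot\nabla'u_3^\nu=\nu\Delta u_3^\nu,\qquad\|u_3^\nu(t)\|_{L^2}\le\|v_0\|_{L^2}.$$
So the family $(u_3^\nu)$ is relatively compact in $C([0,T];L^2_{weak})$, and each limit solves the transport equation with velocity $(u^0)'$ in the open square. The flow of $(u^0)'$ is smooth and preserves the open square. Testing against transported functions of compact support shows that the limit is $v^0$. Since $v^0\in C([0,T];L^2)$ and $\|v^0(t)\|_{L^2}=\|v_0\|_{L^2}$,
$$\|u_3^\nu(t)-v^0(t)\|^2_{L^2}\le2\la{v^0(t)-u_3^\nu(t),v^0(t)}\to0$$
uniformly on $[0,T]$.
\end{proof}

\end{document}
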